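# The Sathe–Selberg formula for $n^2+1$

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let $N_k(x)$ be the number of integers $n\le x$ such that $n^2+1$ has exactly $k$ distinct prime factors. We prove the conjectured formula for $N_k(x)$, with relative error $O(e^{-2\kappa/3})$, when $\kappa=k/\log\log x$ stays bounded. The known upper bound therefore has the true order once $\kappa$ exceeds an absolute constant, and the asymptotic formula holds when $\kappa$ tends slowly to infinity. A Selberg–Delange formula for $n^2+1$ follows, with the same relative error.

**Keywords:** Selberg–Delange method, local laws, quadratic polynomials, parity problem, distribution of divisors.

**2020 Mathematics Subject Classification:** 11N37, 11N32, 11N25.

## 1. Introduction and statement of results

The Selberg–Delange method was devised to count integers with a prescribed number $\omega(n)$ of distinct prime factors: see Sathe [23], Selberg [24] and Delange [3]. Granville and Koukoulopoulos [9], and La Bretèche and Tenenbaum [1], have shown that little information on the values of a multiplicative function at primes is needed. It remains essential, however, that the set of summation be multiplicative. For the values of a polynomial there is no Euler product, and the original counting problem is open.

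We consider the first irreducible case. Let $\log_j$ be the $j$-th iterate of the logarithm and $\mathfrak r(m)$ the number of roots of $n^2+1$ modulo $m$. Put
$$N_k(x):=\#\{n\le x:\omega(n^2+1)=k\},\qquad 
\lambda(\kappa):=\frac{2^{\kappa-1}}{\Gamma(\kappa+1)}\prod_p\Big(1+\frac{(\kappa-1)\mathfrak r(p)}p\Big)\Big(1-\frac1p\Big)^{\kappa-1}.$$
For bounded $\kappa:=k/\log_2x$, one expects
$$N_k(x)\sim\lambda(\kappa)\frac{x(\log_2x)^{k-1}}{(k-1)!\,\log x}.\tag{1.1}$$
The case $k=1$ is the Hardy–Littlewood conjecture on primes $n^2+1$.

Halberstam [11] proved the corresponding central limit theorem. Tenenbaum [26] proved that $N_k(x)$ is at most a constant multiple of the right-hand side of (1.1). The parity obstruction prevents a sieve from giving a lower bound for an individual $k$. For instance, Iwaniec's theorem [15] produces values with one or two prime factors without deciding between the two; see [27] for known results on parity. An asymptotic formula is classical for the divisor function of $n^2+1$ [13], but none is known for $\tau_3$. Grimmelt, Merikoski, Pandey and Pascadi [10] treat $\tau_3$, the Möbius function and primes on $n^2+h$ for almost all $h$ in a long range. Recent work settles analogous questions for two linear forms and for shifted primes [21], [28], including the local laws of $p+2$ [14]. To our knowledge, no lower bound of the order (1.1) has been published for a fixed irreducible polynomial of degree at least 2, in any range of $\kappa$.

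**Theorem 1.1.** *Let $R>0$. For $x\ge x_0(R)$, $1\le k\le R\log_2x$ and $\kappa:=k/\log_2x$, we have*
$$N_k(x)=\big\{1+O(e^{-2\kappa/3})\big\}\,\lambda(\kappa)\frac{x(\log_2x)^{k-1}}{(k-1)!\,\log x},$$
*where the implied constant is absolute.*

Thus Tenenbaum's bound is sharp for all sufficiently large bounded $\kappa$, whatever the parity of $k$. Moreover, (1.1) holds if $\kappa\to\infty$ sufficiently slowly.

**Corollary 1.2.** *For $\varrho\ge1$ and $x\ge x_1(\varrho)$, we have, with absolute implied constants,*
$$\sum_{n\le x}\varrho^{\omega(n^2+1)}=\big\{1+O(e^{-2\varrho/3})\big\}\varrho\lambda(\varrho)x(\log x)^{\varrho-1},\qquad 
\sum_{n\le x}(-\varrho)^{\omega(n^2+1)}\ll e^{-2\varrho/3}\sum_{n\le x}\varrho^{\omega(n^2+1)}.$$

The proof has two parts. We first count factorizations $n+i=\bar\alpha\beta$ with $|\alpha|\asymp|\beta|$, where the large prime factors of $\alpha$ and $\beta$ are prescribed at will. We then show that almost all integers counted by $N_k(x)$ have such a factorization when $\kappa$ is large.

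To state the first part, put
$$\mathcal L:=\log x,\quad L:=\log_2x,\quad v:=\lceil(\log L)^2\rceil,\quad K:=\lceil\mathcal L^{1/4}\rceil,\quad E(c):=\exp\lceil\mathcal L^c\rceil.$$
A Gaussian integer $\alpha$, of norm $N\alpha$, is *primitive* if no rational prime divides it. It is *$z$-sifted* if $N\alpha$ has no prime factor $\le z$. Let $\gamma$ be strongly multiplicative, with $\gamma(2)=2$ and $\gamma(p)=(p-1)/(p-2)$ for $p>2$. Set $\mathfrak H:=\prod_p(1-\mathfrak r(p)/p)(1-1/p)^{-1}$.

Given $y\le E(0.01)$, $z:=y^v$ and an integer $r\ge\sqrt L$, consider non-empty sets of Gaussian integers as follows.

(i) $\mathcal S$ is the set of products $s_0s_1\cdots s_r$ with $s_j\in\mathcal S_j$, where $|\mathcal S_j|\ge K^{r+1}$ for $j\ge1$. These products are primitive and pairwise non-associate, with norms in $]S,2S]$, where $2S\le y$.

(ii) The elements of $\mathcal P$ have distinct prime norms in $]P,2P]$, where $E(0.3)\le P\le E(0.31)$.

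(iii) $\mathcal Q$ consists of all Gaussian integers whose norm is a prime in a given subinterval of $]Y,2Y]$, where $E(0.8)\le Y\le E(0.81)$. The set $\mathcal Q'$ is defined likewise, with $E(0.9)\le Y'\le E(0.91)$.

(iv) $\mathcal F$ and $\mathcal G$ are arbitrary sets of $z$-sifted integers.

**Theorem 1.3.** *For $(s,\varpi,\mu,a,\varpi',\nu)\in\mathcal S\times\mathcal Q\times\mathcal F\times\mathcal P\times\mathcal Q'\times\mathcal G$, put $\alpha:=s\varpi\mu$ and $\beta:=a\varpi'\nu$. Assume that always $x/10\le N\alpha\le x$ and $1.2\le|\beta/\alpha|\le1.8$. Let $T$ be the number of sextuples for which $\bar\alpha\beta=n+i$ with $n\ge1$. Then, uniformly as $x\to\infty$,*
$$T=\{1+o(1)\}\frac{\mathfrak H}8\sum\frac{\gamma(Ns)}{|\alpha\beta|}+O\big(x\mathcal L^{-r/33}\big),\tag{1.2}$$
*where the sum is over all sextuples.*

Several ideas are borrowed. High traces of divisibility graphs were introduced in this subject by Helfgott and Radziwiłł [12] and developed by Pilatte [22]. Lists of marked primes and graphs defined by determinants occur in the work of OpenAI [21]; see also [14], [28]. We use no result from these papers. Our first application of Cauchy's inequality is that of Daboussi and Kátai [17]. Lemma 2.2 is a variant of the bilinear estimate of Duke, Friedlander and Iwaniec [4]. Lemma 3.1 follows Matomäki and Radziwiłł [19], whose method was adapted to sectors in [16]. Section 4 combines Erdős's splitting [5] with the idea of following the set of divisors as primes are adjoined, due to Maier and Tenenbaum [18]; see also Ford [7].

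## 2. Auxiliary estimates

Write $[\alpha,\beta]:=\operatorname{Im}(\bar\alpha\beta)$ and $\xi(\alpha):=\alpha/|\alpha|$. Let $\mathcal U\simeq\mathrm{SL}_2(\mathbb Z)$ be the set of pairs of Gaussian integers with $[\alpha,\beta]=1$. For such a pair, put $u:=\operatorname{Re}(\beta/\alpha)$, so that $\beta/\alpha=u+i/N\alpha$. The notation $A\lesssim B$ means $A\ll\mathcal L^{O(1)}B$.

Fix a smooth $W:\mathbb C\to[0,1]$, supported in $|\zeta-\frac32|<\frac12$ and equal to 1 for $|\zeta-\frac32|\le\frac25$. For $n\ge1$, put
$$W_n(\alpha,\beta):=W(\beta/\alpha)\mathbf 1_{[\alpha,\beta]=n}.$$
We use three elementary facts.

**(F1)** The arguments of distinct primitive integers of norm $\le Z$ differ by at least $1/Z$. For coefficients supported on these integers, the large sieve thus gives $\sum_{|j|\le J}|\sum c_\alpha\xi(\alpha)^j|^2\ll(J+Z)\sum|c_\alpha|^2$.

**(F2)** If $W_n(\alpha,\beta)\ne0$, then $|\alpha|<|\beta|<2|\alpha|$ and $0<\arg(\beta/\alpha)\le n/N\alpha$. For given $n$, a primitive $\alpha$ determines $\beta$, since the solutions of $[\alpha,\beta]=n$ form one class modulo $\mathbb Z\alpha$. Likewise a primitive $\beta$ determines $\alpha$.

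**(F3)** If $\alpha$ is primitive, $b\mid\alpha$ and $[\alpha,\beta]=Nb$, then $b\mid\beta$. Indeed the class of solutions contains $b\beta_0$, where $[\alpha/b,\beta_0]=1$.

**Lemma 2.1.** *There is an absolute $c>0$ with the following property. For any $q,Z\ge1$ and any interval $I$, the number of pairs of $\mathcal U$ in a given class of $\mathrm{SL}_2(\mathbb Z/q\mathbb Z)$, with $N\alpha\le Z$ and $u\in I$, is*
$$\frac{6Z|I|}{\pi|\mathrm{SL}_2(\mathbb Z/q\mathbb Z)|}+O\big((1+|I|)Z^{1-c}\big).$$

*Proof.* This is the lattice point estimate for congruence subgroups [8]; we recall why it is uniform. By the substitutions $\beta\mapsto\beta+j\alpha$, we may assume $I\subset[0,1]$. Haar measure is $\mathrm d^2\alpha\,\mathrm du$. Multiplication on either side by an $\varepsilon$-neighbourhood of the identity moves $u$ and $\log N\alpha$ by $O(\varepsilon)$. By Selberg's eigenvalue bound, convolution with the indicator of our region has norm $\ll Z^{1-c'}$ on functions of mean zero, uniformly in $q$. Smoothing gives the error $O(\varepsilon Z+\varepsilon^{-3}Z^{1-c'})$. ∎

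For a periodic function $\psi$ on $\mathbb Z[i]$ and a primitive $\alpha$, let $\psi^*(\alpha)$ be the mean of $\psi(\beta)$ over the solutions of $[\alpha,\beta]=1$.

**Lemma 2.2.** *Let $E(0.8)\le Y\le E(0.91)$ and $q\le\sqrt Y$. Let $f_1,f_2,\psi$ be bounded by 1, with $f_1$ supported on integers of prime norm in $]Y,2Y]$ and $\psi$ defined modulo $q$. If $V$ is supported in a fixed compact subset of $]0,\infty[^2$, then*
$$\sum_{(\alpha,\beta)\in\mathcal U}(f_1*f_2)(\alpha)\psi(\beta)V\Big(u,\frac{N\alpha}x\Big)=\sum_{\alpha\text{ primitive}}(f_1*f_2)(\alpha)\psi^*(\alpha)\int V\Big(u,\frac{N\alpha}x\Big)\mathrm du+O\Big(\frac{x\|V\|_{C^2}}{\sqrt Y}\Big).$$

*Proof.* By partial summation, we may replace $V$ by the conditions $u\in I$ and $N\alpha\le Z$, where $|I|\ll1$ and $Z\ll x$. For primitive $\alpha$, put
$$\mathcal E(\alpha):=\sum_{[\alpha,\beta]=1,\ u\in I}\psi(\beta)-|I|\psi^*(\alpha),$$
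and put $\mathcal E(\alpha):=0$ otherwise. For any $(\alpha,\beta)\in\mathcal U$ we have $\mathcal E(\alpha)=e(u)$, where the function $e$ depends only on the pair modulo $q$. It is bounded, has period $q$ and mean zero, and has variation $O(q)$ on a period. Hence $\hat e(j)\ll q/|j|$.

By Cauchy's inequality, the square of the error is
$$\ll\frac xY\sum_{\varpi,\varpi'}\Big|\sum_{N\mu\le Z/\max(p,p')}\mathcal E(\varpi\mu)\overline{\mathcal E(\varpi'\mu)}\Big|,\qquad p:=N\varpi,\quad p':=N\varpi'.$$
The terms with $p=p'$ contribute $\ll x^2/Y$.

If $p\ne p'$, only primitive $\alpha':=\varpi\varpi'\mu$ matter. Average over the $q$ pairs $(\alpha',\beta')\in\mathcal U$ whose parameter $u$ lies in $[0,q[$. The pairs $(\varpi\mu,\bar\varpi'\beta')$ and $(\varpi'\mu,\bar\varpi\beta')$ lie in $\mathcal U$, with parameters $p'u$ and $pu$. On each class of $(\alpha',\beta')$ modulo $qpp'$, the summand is therefore of the form $e(p'u)\overline{e'(pu)}$. Its mean over a period is
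$$\sum_{j\ne0}\hat e(pj)\overline{\hat e'(p'j)}\ll q^2/Y^2.$$
A proportion $\ll Y^{-2}$ of the classes satisfy $\varpi\varpi'\mid\alpha'$. Lemma 2.1 thus bounds the inner sum by $O(xq^2/Y^3+x^{1-c/2})$, which suffices. ∎

We next recall two results of Coleman [2] on Hecke $L$-functions of $\mathbb Q(i)$, with modulus $q$ and frequency $j$. Put $H:=|j|+|t|+10$.

- There are no zeros with $\sigma\ge1-c/\max\{\log q,(\log H)^{2/3}(\log_2H)^{1/3}\}$, apart from a possible real zero attached to a real character.
- For $q=1$, $j\ne0$ and $1-c\le\sigma\le1$, the function is $\ll H^{C(1-\sigma)^{3/2}}(\log H)^{2/3}$.

By the Landau–Page theorem, at most one primitive character inducing a character to a modulus $q\le z$ has a real zero $>1-c/\log z$. Call it $\chi_1$, and put $\chi_1:=0$ if there is none. By uniqueness, $\chi_1$ is Galois invariant. The associated quartic field is then Galois and contains $i$, so it is biquadratic. Hence $\chi_1(\mu)=(d_1/N\mu)$, a Kronecker symbol, for a fundamental discriminant $d_1\ll z$. We have $|d_1|\to\infty$ with $z$.

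**Lemma 2.3.** *(a) Let $\chi$ be a character of $(\mathbb Z[i]/q)^*$ with $q\le z$, and let $|j|\le x^2$. Unless $j=0$ and $\chi$ is principal or induced by $\chi_1$, we have*
$$\sum_{\varpi\in\mathcal Q}\chi(\varpi)\xi(\varpi)^j|\varpi|^{it}\ll(1+|t|)Y/z.$$
*(b) Let $\mathcal J\subset[-x^2,x^2]$ be a set of at most $E(0.72)$ integers, and let $Z\ge\sqrt x$. Then*
$$\sum_{j\in\mathcal J}\Big|\sum_{N\mu\le Z}c_\mu\xi(\mu)^j\Big|^2\ll Z\sum|c_\mu|^2.$$

*Proof.* In (a), the sum vanishes unless $\chi\xi^j$ is trivial on units. In that case the zero-free region gives a saving $\exp(-\mathcal L^{0.1})$ for $t=0$, and partial summation concludes. For (b), Mellin inversion and Coleman's upper bound give $\sum_{\mu\ne0}e^{-N\mu/Z}\xi(\mu)^j\ll Z^{1-c'}$ for $0<|j|\le2x^2$. Apply the Halász–Montgomery inequality. ∎

## 3. Proof of Theorem 1.3

### 3.1. Preparation

Put $\Delta:=K^r$. Note that $\Delta\le y$ and $|\mathcal S|\ll S$. For a function $f$ on $\mathbb Z[i]$, let
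$$T(f):=\sum_{\mu\in\mathbb Z[i]}f(\mu)\sum_{s,a,\varpi',\nu}W_1(s\mu,a\varpi'\nu).$$
Then $T=T(\mathbf 1_{\mathcal Q}*\mathbf 1_{\mathcal F})$. We replace $\mathbf 1_{\mathcal F}$ by a smoother function.

If $\chi_1\ne0$, we may assume, after splitting $\mathcal F$, that $\chi_1$ takes a constant value $\varepsilon=\pm1$ on $\mathcal F$. Let $\mathfrak v\sim(4/\pi)\prod_{p\le z}(1-1/p)$ be the density of $z$-sifted integers. Let $B\ge0$ be smooth, supported in $[-1,1]$, with integral 1. Define
$$\sigma(t):=\frac z{\pi\mathfrak vt}\sum_{\mu\in\mathcal F}B\Big(z\log\frac t{N\mu}\Big),\qquad 
\varphi^\sharp(\mu):=\{1+\varepsilon\chi_1(\mu)\}\sigma(N\mu)\mathbf 1_{\mu\ z\text{-sifted}}.$$
By the fundamental lemma, the sum of $1+\varepsilon\chi_1$ over $z$-sifted integers of norm $\le t$ is $\pi\mathfrak vt\{1+O(z^{-3})\}$ for $t\ge\sqrt x$. Hence $\sigma^{(j)}(t)\ll_j(z/t)^j$. By partial summation, $\varphi:=\mathbf 1_{\mathcal F}-\varphi^\sharp$ satisfies
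$$\varphi\ll1,\qquad\sum_{N\mu\le t}\varphi(\mu)\ll t/z,\qquad\sum_{N\mu\le t}\chi_1(\mu)\varphi(\mu)\ll t/z.\tag{3.1}$$

We now evaluate $T(\mathbf 1_{\mathcal Q}*\varphi^\sharp)$. Fix $s$, $\varpi$ and a primitive $z$-sifted $\beta$ with $\varpi\nmid\beta$. As $\alpha$ runs over the solutions of $\bar\alpha\beta=n+i$, the integer $n$ runs over a progression of difference $N\beta$. The condition $s\varpi\mid\alpha$ thus has density $1/N(s\varpi)$. Given this condition, $\alpha/s$ is $z$-sifted with density
$$\mathfrak c(s):=\gamma(Ns)\prod_{p\le z}(1-\mathfrak r(p)/p).$$

On these $\alpha$, the mean of $\chi_1(\alpha/s)$ is a product of local means. At an odd prime $p\mid d_1$, the local mean vanishes if $p\mid Ns$. Otherwise its modulus is at most $1/(p-2)$, because $\sum_{n\bmod p}\big(\frac{n^2+1}p\big)=-1$. The mean is therefore $o(1)$.

Detect the primes dividing $d_1$ exactly, and the other primes $\le z$ by upper and lower sieves of level $z^L$. Apply Lemma 2.2 to the pair $(\bar\beta,\bar\alpha)$, with the prime variable $\bar\varpi'$. The moduli and the number of applications are $Y^{O(1)}=Y'^{\,o(1)}$. We obtain
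$$T(\mathbf 1_{\mathcal Q}*\varphi^\sharp)=\{1+o(1)\}\sum_{s,\varpi}\frac{\mathfrak c(s)}{N(s\varpi)}\sum_{a,\varpi',\nu}\int_0^\infty\sigma\Big(\frac{u^2N\beta}{N(s\varpi)}\Big)\mathrm du+O(x/\sqrt z).$$
The remainder includes the terms where $\beta$ is imprimitive or divisible by $\varpi$, which are $\lesssim x/z$. The integral equals
$$\{1+o(1)\}\sum_{\mu\in\mathcal F}\frac{|s\varpi|}{2\pi\mathfrak v|\mu\beta|}.$$
Since $\mathfrak c(s)/(2\pi\mathfrak v)\sim\mathfrak H\gamma(Ns)/8$, this gives the main term of (1.2).

It remains to prove that $f:=\mathbf 1_{\mathcal Q}*\varphi$ satisfies
$$T(f)\lesssim x\Delta^{-1/8}.\tag{3.2}$$
The function $f$ is real and $\lesssim1$. It is supported on $z$-sifted $\mu$ with $x/30<SN\mu\le2x$.

### 3.2. Reduction

Let $\mathcal R$ be the set of primitive $y$-sifted integers. If $s\in\mathcal S$ and $\mu\in\mathcal R$, then $s\mu$ is primitive and determines both factors. An integer of norm $\le x^3$ has at most $\mathcal L$ divisors in $\mathcal P$. Put
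$$\Phi(\beta):=\mathbf 1_{\mathcal R}(\beta)\sum_{s,\mu}f(\mu)W_1(s\mu,\beta).$$
By (F2), $\Phi\lesssim1$. Cauchy's inequality gives
$$T(f)^2\lesssim\frac xP\sum_{a,b\in\mathcal P}\sum_{\nu\in\mathbb Z[i]}\Phi(a\nu)\Phi(b\nu).$$
The terms $a=b$ of the sum total $\lesssim x$. Averaging over partitions, we find a partition $\mathcal P=\mathcal A\sqcup\mathcal B$ such that $T(f)^2\lesssim(x/P)(x+|\Sigma|)$, where
$$\Sigma:=\sum_{b\in\mathcal B}\sum_\beta\Phi(\beta)h(b\beta),\qquad h(w):=\sum_{a\in\mathcal A,\ a\mid w}\Phi(w/a).$$

A *list* $\Lambda$ consists of one element of $\mathcal S_0$ and, for each $j\ge1$, an ordered row of $K$ distinct elements of $\mathcal S_j$. A *selector* $\iota$ specifies one position in each of these $r+1$ rows. There are $\Delta$ selectors. The products $\Lambda(\iota)\in\mathcal S$ of the selected entries are distinct. Let $\mathbb E$ denote the mean over all lists, whose number is $n_0\le(10y)^K$. Each $\Lambda(\iota)$ is uniformly distributed on $\mathcal S$. Put
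$$H_\Lambda(m,n):=\frac1\Delta\sum_\iota\sum_wW_n(\Lambda(\iota)m,w)h(w).$$
For $m\in\mathcal R$ we have $H_\Lambda(m,n)\lesssim1$.

Expand $\Phi$ in $\Sigma$ and put $m=b\mu$. The terms with $\bar b\mid\mu$ total $\lesssim x$. For the others we have $m\in\mathcal R$, and by (F3) their sum is
$$|\mathcal S|\,\mathbb E\sum_{b\in\mathcal B}\sum_{m\in\mathcal R,\ b\mid m}f(m/b)H_\Lambda(m,Nb).$$
Set $\eta_b(m):=\mathbf 1_{b\mid m}-1/(Nb+1)$. A second application of Cauchy's inequality gives $\Sigma^2\lesssim x^2+xPS(\mathcal X_1+\mathcal X_2)$, with
$$\mathcal X_1:=\mathbb E\sum_{b\in\mathcal B}\sum_{m\in\mathcal R}\eta_b(m)H_\Lambda(m,Nb)^2,\qquad 
\mathcal X_2:=\mathbb E\sum_{b\in\mathcal B}\sum_{m\in\mathcal R}\frac{H_\Lambda(m,Nb)^2}{Nb+1}.$$
So (3.2) will follow from
$$\mathcal X_1,\ \mathcal X_2\lesssim\frac{xP}{S\sqrt\Delta}.\tag{3.3}$$

### 3.3. Main estimate: closed walks

Here we bound $\mathcal X_1$. The letter $C$ denotes varying absolute constants.

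A *vertex* is a triple $\mathbf v=(a,\mu,\Lambda')$, where $a\in\mathcal A$, $\mu\in\mathcal R$, $\sqrt x\le N\mu\le x^2$, and $\Lambda'$ is a list. Put $F(\mathbf v):=f(\mu)$. This function is supported on the set $\mathcal V$ of vertices with $x/30<SN\mu\le2x$. We have $|\mathcal V|\ll n_1:=n_0xP/S$. Define
$$J(m,n,\Lambda;\mathbf v):=\frac1\Delta\sum_\iota\sum_{\beta\in\mathcal R}W_1(\Lambda'(\iota)\mu,\beta)\,W_n(\Lambda(\iota)m,a\beta),$$
where $\iota$ runs over the selectors outside which $\Lambda$ and $\Lambda'$ agree.

The sum $\sum_{\mathbf v}J(m,n,\Lambda;\mathbf v)F(\mathbf v)$ is $H_\Lambda(m,n)$ with some terms omitted. These are the terms in which the element $s$ occurring in $\Phi$ has a component equal to an unselected entry of $\Lambda$. Given the selected entries, a term is omitted with probability at most $r/\Delta$, by (i). Moreover $\sum_b\sum_{Nm\ll xP/S}|\eta_b(m)|\ll xP/S$. Hence
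$$\mathcal X_1-\langle F,ZF\rangle/n_0\lesssim xP/(S\Delta),\tag{3.4}$$
where $Z$ is the real symmetric matrix
$$Z(\mathbf v,\mathbf v'):=\sum_{b\in\mathcal B}\sum_{m\in\mathcal R}\sum_\Lambda\eta_b(m)J(m,Nb,\Lambda;\mathbf v)J(m,Nb,\Lambda;\mathbf v').$$

An entry of $Z$ is a sum over *steps*. A step from a vertex $(a,\mu,\cdot)$ to a vertex $(a',\mu',\cdot)$ has weight
$$\Delta^{-2}\eta_b(m)\,W_1(s_1\mu,\beta)\,W_{Nb}(s_2m,a\beta)\,W_{Nb}(s_3m,a'\beta')\,W_1(s_4\mu',\beta'),\tag{3.5}$$
with $\beta,m,\beta'\in\mathcal R$ and $s_1,\dots,s_4\in\mathcal S$. A first selector picks $s_1$ from the list, and $s_2$ takes its place. A second selector picks $s_3$ from the new list, and $s_4$ takes its place.

**Weights of steps.** The initial vertex, the two selectors, $b$ and $a'$ determine the step, by (F2). Here $a\beta$ is primitive, since its content divides both $Na$ and $Nb$. There are at most $\mathcal L$ choices for $a'$. By (F3), $|\eta_b(m)|\le\mathbf 1_{b\mid\beta}+1/P$. The steps from a given vertex therefore have total absolute weight at most $2\mathcal L^2$.

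For given $b$, at most one first selector leads to $b\mid\beta$. Indeed, suppose that $(s,\beta)$ and $(\tilde s,\tilde\beta)$ both do. Since $[\mu,\bar s\beta]=[\mu,\bar{\tilde s}\tilde\beta]=1$, we have $\bar s\beta-\bar{\tilde s}\tilde\beta=g\mu$, with $g\in\mathbb Z$ and $|g|\le8S<P$. As $\mu$ and $\beta$ are coprime, $b$ divides $g$, so $g=0$. Since $\beta$ and $\tilde\beta$ are $y$-sifted, it follows that $s=\tilde s$. Thus the steps with given initial vertex and given $b$ have total absolute weight at most $2\mathcal L/\Delta$.

Let $\ell:=2\lceil\mathcal L^{1/3}\rceil$. We claim that
$$\sum_{\mathbf v\in\mathcal V}Z^\ell(\mathbf v,\mathbf v)\ll n_1\big(4\mathcal L^2/\sqrt\Delta\big)^\ell.\tag{3.6}$$
The left-hand side is a sum over closed walks of $\ell$ steps, with primes $b_1,\dots,b_\ell\in\mathcal B$.

If no prime occurs exactly once, then at least $\ell/2$ steps repeat an earlier prime. For each initial vertex, these walks contribute at most
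$$2^\ell(2\ell\mathcal L/\Delta)^{\ell/2}(2\mathcal L^2)^{\ell/2},$$
which is acceptable. We show that the other walks cancel.

**Types.** Let $\theta_0,\dots,\theta_{4\ell}$ be the successive integers $\mu,\beta,m,\beta',\mu',\dots$ of a closed walk. We rescale them to numbers $w_i=\zeta_i\theta_i$. On the step (3.5), these numbers are
$$\zeta a\mu,\qquad\frac{\zeta a}{s_1}\beta,\qquad\frac{\zeta s_2}{s_1}m,\qquad\frac{\zeta s_2a'}{s_1s_3}\beta',\qquad\frac{\zeta s_2s_4}{s_1s_3}a'\mu'.$$
On the first step we take $\zeta=s_1/a$, and each later step starts from the last number of the preceding one. Then $(w_0,w_1)=(s_1\mu,\beta)\in\mathcal U$. We call this pair the *root*. The arguments of $W$ in (3.5) are the ratios of consecutive $w_i$, in one order or the other.

Write $w_{i+1}=c_iw_i+c_i'w_{i-1}$, with $c_i,c_i'\in\mathbb Q$. Divide these three numbers by $\zeta_i$ and clear denominators, which are $\le P^{O(1)}$. The resulting Gaussian integers have comparable moduli, and consecutive determinants $\le P^{O(1)}$. All three determinants are therefore $\le P^{O(1)}$, and so are the heights of $c_i$ and $c_i'$.

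The *type* of the walk consists of its lists, its selectors, its primes $a$ and $b$, and the numbers $c_i,c_i'$. There are at most $n_0P^{O(\ell)}\le E(2/3)$ types. A walk is determined by its type and root.

Fix a type that occurs, with some prime $b$ appearing exactly once. Then $w_i=g_iw_0+g_i'w_1$, with fixed rationals $g_i,g_i'$. Let $D\le P^{O(\ell)}$ be the product of the norms of all the $s_j$ and $a$ along the walk, counted with multiplicity. The numbers $D\zeta_i^{\pm1}$, $Dg_i$ and $Dg_i'$ are integral. By (F2),
$$|w_i/w_0|^{\pm1}\le C^\ell,\qquad|\arg(w_i/w_0)|\le C^\ell/x,\qquad\text{whence}\quad|g_i|,|g_i'|\le C^\ell.$$

Now let the root range over $\mathcal U$, with $Nw_0$ in the interval prescribed by $\mathcal V$, and define $\theta_i:=(g_iw_0+g_i'w_1)/\zeta_i$. We examine when this gives a closed walk, and with what weight.

- The determinant conditions in (3.5) hold for every root.
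- Closure holds for every root. Indeed, for one root $w_{4\ell}/w_0=\zeta_{4\ell}/\zeta_0$. This number lies in $D^{-2}\mathbb Z[i]$ and has imaginary part $\ll C^\ell/x$, so it is real. Hence $g_{4\ell}'=0$ and $g_{4\ell}=\zeta_{4\ell}/\zeta_0$.
- At primes dividing $D$, the conditions $\theta_i\in\mathcal R$ depend only on the root modulo $D^3$.
- For $p\nmid D$ we have $(g_i,g_i')\not\equiv(0,0)\pmod p$, because the type occurs. So $\theta_i$ is uniformly distributed on the non-zero classes modulo $p$ as the root runs over $\mathrm{SL}_2(\mathbb F_p)$. If $p>y$, there is no condition at $p$. If $p\le y$, we must exclude a proportion $\ll\ell/p$ of the classes.
- The product of the factors $W$ is a smooth function of $\tau=w_1/w_0=u+i/Nw_0$. On its support, $|g_i+g_i'\tau|\ge2^{-4\ell}$, so it is $C^\ell$-Lipschitz. We may thus replace $\tau$ by $u$.

No $Nb_j$ divides $D$, since $\mathcal A$ and $\mathcal B$ are disjoint. The factor $\eta_{b_j}$ depends only on the root modulo $Nb_j$. The factor attached to the unrepeated prime $b$ has mean zero, because exactly one in $Nb+1$ of the non-zero classes modulo $Nb$ is divisible by $b$.

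Detect the conditions at primes $p\le y$, $p\nmid D$, by inclusion–exclusion, truncated at $t:=\lceil\mathcal L^{0.8}\rceil$ primes. All the moduli, and the number of terms, are $x^{o(1)}$. In Lemma 2.1 every main term vanishes, by the Chinese remainder theorem. By Bonferroni's inequalities and the same lemma, the type contributes
$$\ll x(C\ell L)^t/t!+x^{1-c/2}\ll xe^{-t}.$$
Summing over types proves (3.6), since $\Delta^\ell\le E(0.35)$.

**Conclusion.** Along a walk of $\ell$ steps starting in $\mathcal V$, the argument of $a\mu$ times the product of all entries of the list changes by at most $C^\ell/x$, by (F2). By (F1), such a walk has at most $Pn_0C^\ell\le(2C)^\ell$ possible endpoints in $\mathcal V$.

The matrix $Z^\ell$ is positive semidefinite, so $2|Z^\ell(\mathbf v,\mathbf v')|\le Z^\ell(\mathbf v,\mathbf v)+Z^\ell(\mathbf v',\mathbf v')$. The spectral theorem and Jensen's inequality now give
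$$|\langle F,ZF\rangle|^\ell\le\|F\|_2^{2\ell-2}\langle F,Z^\ell F\rangle\le C^\ell\|F\|_\infty^{2\ell}\,n_1^{\ell-1}\sum_{\mathbf v\in\mathcal V}Z^\ell(\mathbf v,\mathbf v).$$
With (3.4) and (3.6), this proves (3.3) for $\mathcal X_1$.

### 3.4. An auxiliary estimate

For a class $w_0$ modulo $q$, put
$$\hat h(j,t):=\sum_{w\equiv w_0\ (\mathrm{mod}\ q)}h(w)\xi(w)^j|w|^{it}.$$
Applying (F1) for each $a\in\mathcal A$ gives
$$\sum_{|j|\le J}|\hat h(j,t)|^2\lesssim(J+x)xP^2.\tag{3.7}$$

**Lemma 3.1.** *Let $A>0$ be fixed. For $q,|t|\le y^A$, we have $\sum_{|j|\le xy^A}|\hat h(j,t)|^2\ll_A(xP)^2y^{-A}$.*

*Proof.* Exponents $O(1)$ may depend on $A$. Recall that $y^{O(1)}=z^{o(1)}$. Splitting into classes modulo $q$, we write $\hat h(j,t)$ as a sum of at most $q^2$ products $U(j)U'(j)$, where
$$U(j):=\sum_{a\in\mathcal A,\ a\equiv a_0}\xi(a)^j|a|^{it},\qquad U'(j):=\sum_{\beta\equiv\beta_0}\Phi(\beta)\xi(\beta)^j|\beta|^{it}.$$
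By (F1), the $j$ with $|U(j)|\le P/z$ contribute acceptably. Let $\mathcal J$ be the set of the others.

Products of elements of $\mathcal A$ are primitive. Applying (F1) to $U^e$, with $e:=\lfloor\mathcal L/\log P\rfloor$, we get
$$|\mathcal J|\ll Pz(2ez^2)^e=o(E(0.72)).$$
It now suffices to show that
$$\sum_{j\in\mathcal J}|U'(j)|^2\ll x^2y^{O(1)}/z.\tag{3.8}$$

In $\Phi$, replace the condition that $\beta$ be $y$-sifted by an upper sieve $\sum_{d\mid N\beta}\lambda_d^+$ of level $E(0.76)$. By the fundamental lemma, this changes $U'(j)$ by $O(x/E(0.74))$.

For $(\alpha,\beta)\in\mathcal U$ with $N\alpha\asymp x$, we may write
$$W(\beta/\alpha)\xi(\beta)^j|\beta|^{it}=\xi(\alpha)^jV_j(u,N\alpha/x),$$
where $V_j$ is compactly supported and its derivatives of any fixed order are $\ll y^{O(1)}$. For each $s$ and $d$, apply Lemma 2.2 with $\psi(\beta)=\mathbf 1_{\beta\equiv\beta_0\,(q)}\mathbf 1_{d\mid N\beta}$, absorbing $\xi^j$ in the coefficients. The errors again total $O(x/E(0.74))$. These errors are negligible in (3.8).

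The mean $\psi^*(s\mu)$ depends on $\mu$ only modulo $q$. Indeed, at a prime $p\mid d$ with $p\nmid q$, we can substitute $\bar\mu\beta$ for $\beta$. The local density at such a prime is at most $2/p$, so $\sum_d\lambda_d^+\psi^*(s\mu)\ll y^{O(1)}$.

Expand this function of $\mu$ in characters modulo $q$. Apply Mellin inversion to $\int V_j\,\mathrm du$, whose transform is $\ll y^{O(1)}(1+|t'|)^{-3}$ uniformly in $j$. We are reduced to proving
$$\sum_{j\in\mathcal J}\Big|\sum_{\mu\text{ primitive}}f(\mu)\chi(\mu)\xi(\mu)^j|\mu|^{it'}\Big|^2\lesssim(1+|t'|)^2x^2/z.$$

There are $\ll x/z$ imprimitive $z$-sifted integers of norm $\ll x$, so Lemma 2.3(b) allows us to drop primitivity. The inner sum is then the product of a sum over $\mathcal Q$ and a sum with coefficients $\varphi$, supported on norms $\ll x/Y$. Apply Lemma 2.3(a) to the first factor and Lemma 2.3(b) to the second. In the cases excluded from (a), apply (3.1) to the second factor instead. ∎

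### 3.5. Completion of the argument

Let $B_0\ge\mathbf 1_{[1,2]}$ be smooth and supported in $[\frac12,3]$. By positivity,
$$\mathcal X_2\le\frac1P\,\mathbb E\sum_nB_0(n/P)\sum_{m\text{ primitive}}H_\Lambda(m,n)^2.$$
Expand the square. The equations $[sm,w]=[s'm,w']=n$ give
$$\bar sw-\bar s'w'=gm,\qquad g\in\mathbb Z,\quad|g|\le8S.$$

If $g=0$, then $s=s'$ and $w=w'$, because $w$ and $w'$ are $y$-sifted. The two selectors then coincide. Given $s$ and $w$, the integer $m$ has norm $\ll xP/S$ and lies in a sector of width $O(1/x)$. By (F1), it takes $\ll P/S$ values. Since $\|h\|_2^2\lesssim xP$, these terms contribute $\lesssim xP/(S\Delta)$.

For fixed $s,s'$ and $g\ne0$, it is enough to show that
$$\frac1P\sum_{w,w'}h(w)h(w')\Omega(w,w')\ll xP/y^3.\tag{3.9}$$
Here the sum is restricted by the condition that $m:=(\bar sw-\bar s'w')/g$ be a primitive integer. With $\zeta:=\bar s'w'/(\bar sw)$, the weight is
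$$\Omega:=B_0\Big(\frac{|sw|^2\operatorname{Im}\zeta}{gP}\Big)W\Big(\frac g{Ns\,(1-\zeta)}\Big)W\Big(\frac{g\zeta}{Ns'\,(1-\zeta)}\Big).$$

Detect primitivity by Möbius inversion over the rational divisors $d$ of $m$. Given $m$, the variable $w$ lies in a sector of width $O(1/x)$, on which $\sum|h(w)|\lesssim P$ by (F1). The terms with $d>y^4$ therefore contribute $\lesssim\sum_{d>y^4}xP/d^2\ll xP/y^4$. For the other $d$, split $w$ and $w'$ into classes modulo $q=d|g|$.

Insert smooth cut-offs for $|w|,|w'|\asymp\sqrt{xP}$. On the support of $\Omega$ we have $|1-\zeta|\gg1/S$ and $\arg\zeta\ll1/x$. As a function of $\log|w|$, $\log|w'|$ and $x\arg\zeta$, the weight is thus supported in a box of bounded size, with derivatives of any fixed order $\ll y^{O(1)}$. Fourier inversion bounds the contribution of each pair of classes by
$$\frac{y^{O(1)}}{xP}\sum_j\iint\frac{|\hat h(j,t)|\,|\hat h'(j,t')|}{(1+|j|/x+|t|+|t'|)^6}\,\mathrm dt\,\mathrm dt',$$
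where $\hat h'$ refers to the second class and the exponent $O(1)$ is absolute. Apply Lemma 3.1, with $A$ large, when $|j|/x,|t|,|t'|\le y^A$, and apply (3.7) elsewhere. This proves (3.9), hence (3.3) and Theorem 1.3. ∎

## 4. Proof of Theorem 1.1

### 4.1. Setting

For bounded $\kappa$, the theorem follows from the upper bound in [26]. We may therefore assume $\kappa_0\le\kappa\le R$, where $\kappa_0$ is a large absolute constant. Implied constants and $C$ are absolute unless otherwise indicated, and $x$ is large in terms of $R$. Latin letters now denote rational integers or real numbers. We write $P^+(m)$ and $P^-(m)$ for the largest and smallest prime factors of $m$, and $m_{\le w}$ for its largest $w$-friable divisor.

Put $X:=x^2$ and $\mathfrak b:=\mathfrak r\gamma$. We compare two measures on the integers $m$ with $\mathfrak r(m)\ne0$. The first, $\mathbf w_1$, is the counting measure on the values $n^2+1$. The second is
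$$\mathbf w_2(m):=\mathfrak H\,\mathfrak b(m)/(2\sqrt m).$$
The letter $\mathbf w$ stands for either.

The classical Selberg–Delange method [25, th. II.5.2 and II.6.3] gives, for bounded $\kappa':=k/\log_2Z$,
$$\sum_{\substack{m\le Z\\\omega(m)=k}}\mathfrak b(m)\sim\frac{G(\kappa')}{\Gamma(\kappa'+1)}\frac{Z(\log_2Z)^{k-1}}{(k-1)!\log Z},\qquad 
G(\kappa):=\prod_p\Big(1+\frac{\kappa\mathfrak r(p)}{p-\mathfrak r(p)}\Big)\Big(1-\frac1p\Big)^\kappa.\tag{4.1}$$
Let $\mathcal N:=\{m\in\,]X/4,X]:\omega(m)=k\}$ and $M:=\mathbf w_2(\mathcal N)$. Partial summation and Stirling's formula give
$$M\sim\frac{\lambda(\kappa)xL^{k-1}}{2(k-1)!\,\mathcal L}\asymp\frac{xG(\kappa)(\log X)^\kappa}{\mathcal L\,\Gamma(\kappa)\kappa^k\sqrt k}.\tag{4.2}$$
By dyadic summation, it suffices to prove
$$\mathbf w_1(\mathcal N)=M\{1+O(e^{-2\kappa/3})\}.\tag{4.3}$$

We shall use the bound
$$\mathbf w\{am'\le X:P^-(m')>w\}\ll\frac{x\,\mathfrak b(a)}{a\log w}\qquad\big(\max(2,P^+(a))\le w\le x/a\big).\tag{4.4}$$
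For $\mathbf w_1$, this is the upper bound sieve in each of the $\mathfrak r(a)$ classes modulo $a$. For $\mathbf w_2$, it follows from [25, th. III.3.5]. Put $\phi(a):=\kappa^{\omega(a)}\mathfrak b(a)/a$. Mertens' formula gives
$$\sum_{P^+(a)\le e^t}\phi(a)\ll G(\kappa)(2t)^\kappa\qquad(t\ge L).\tag{4.5}$$

### 4.2. Regular integers

A *box* is an interval $]e^{j\delta},e^{(j+1)\delta}]$, where $j\in\mathbb Z$ and $\delta:=\lceil L\rceil^{-2}$. Put $y_j:=E(1/200)^{v^j}$, and let $J$ be the largest index with $y_J\le E(0.01)$. Put $y_*:=E(1-10^{-6})$ and $t_*:=\log y_*$. Write $m=m^*m^\circ$, with $m^*:=m_{\le y_*}$.

We call $m$ *regular* if the following conditions hold.

**(R1)** $m_{\le y_{j-1}}\le\sqrt{y_j}$ for $1\le j\le J$, and $m^*\le y_*^v$.

**(R2)** For some $1\le j\le J$, no prime factor of $m$ lies in $]y_{j-1},y_{j+1}]$.

**(R3)** No box in $]E(1/400),y_*]$ contains two prime factors of $m$, counted with multiplicity, and $m^\circ$ is squarefree.

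**(R4)** At least $k/500$ prime factors lie in $I_0:=\,]E(1/400),y_0]$, and at most $k/10^5$ exceed $y_*$. Each of $I_1:=\,]E(0.3),E(0.31)]$, $I_2:=\,]E(0.8),E(0.81)]$ and $I_3:=\,]E(0.9),E(0.91)]$ contains a prime factor.

**Lemma 4.1.** *The irregular elements of $\mathcal N$ have measure $o(M)$.*

*Proof.* Here constants may depend on $R$. The $m\ll X$ divisible by the square of a prime $>y_*$ have measure $\ll x/y_*$. For $\mathbf w_1$ this is Estermann's bound [6].

Let $w:=x^{1/(10\log L)}$. The theorem of Nair and Tenenbaum [20] for $\mathbf w_1$, and [25, th. III.3.5] for $\mathbf w_2$, give
$$\sum_{m\le X}\kappa^{\omega(m)}(m_{\le w})^{1/\log w}\,\mathbf w(m)\ll x\mathcal L^{\kappa-1}.$$
So the $m\in\mathcal N$ with $m_{\le w}>\sqrt x$ have measure $\ll ML^{-4}$.

Every $m\le X$ has at most $20\log L$ prime factors exceeding $w$. By (4.4), any condition on $m_{\le w}\le\sqrt x$ therefore defines a subset of $\mathcal N$ of measure $\ll ML^{O(1)}\mathbb P$. Here $\mathbb P$ is the probability of the condition under the law proportional to $\phi$ on $w$-friable integers.

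Under this law the exponents of distinct primes are independent, and we have the following bounds.

- By Rankin's method, (R1) fails with probability $\ll Le^{-v/2}$.
- Each interval in (R2) is free of prime factors with probability $\gg v^{-2\kappa}$, and $\gg L/\log v$ of these intervals are disjoint. So (R2) fails with probability $\ll e^{-\sqrt L}$.
- By the Brun–Titchmarsh theorem, the first part of (R3) fails with probability $\ll\mathcal L^{-1/400}$.
- The mean numbers of prime factors in $I_0$, in $]y_*,w]$ and in each of $I_1,I_2,I_3$ are asymptotic to $k/400$, $k/10^6$ and $k/100$. Even allowing for $20\log L$ further large primes, Chernoff's bound shows that (R4) fails with probability $\ll e^{-ck}$.

Each of these bounds is smaller than any fixed power of $1/L$. ∎

For regular $m$, let $q_i$ be its least prime factor in $I_i$, for $1\le i\le3$. We call $m$ *balanced* if some $d\mid m^\circ$ satisfies
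$$1.3\le\frac{q_1q_3\sqrt m}{m^*d}\le1.7.\tag{4.6}$$
Put
$$A(a):=\bigcup_{d\mid a}[\log d,\log d+\tfrac18],\qquad A^+(a):=\bigcup_{d\mid a}[\log d,\log d+\tfrac14].$$
Then $m$ is balanced as soon as $A^+(m^\circ)$ contains the point $\log\{q_1q_3\sqrt m/(1.3m^*)\}$. By (R1), this point lies between $(\frac12-o(1))\log X$ and $\frac12\log X$.

### 4.3. An auxiliary estimate

Let $\mathcal D(t)$ be the set of squarefree integers whose prime factors lie in $]y_*,e^t]$.

**Lemma 4.2.** *Let $\kappa^{-10}\log X\le t\le\log X$. Summing over those $a\in\mathcal D(t)$, $a\le x$, for which $A^+(a)$ contains no interval of length $t$, we have*
$$\sum_a\phi(a)(e\kappa)^{(\log a)/t}\le(t/t_*)^\kappa\kappa^{-0.95\kappa}.$$

*Proof.* Call $b$ *dense* if $A(b)$ fills more than nine tenths of some interval of length $2t$. If $b$ and $b'$ are coprime and dense, then $A^+(bb')=A(b)+A(b')$ contains an interval of length $t$, by the pigeonhole principle.

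Suppose that $b$ is not dense, and put
$$D_b(\tau):=|(A(b)+\tau)\setminus A(b)|/|A(b)|.$$
This function is even, subadditive and 8-Lipschitz. Its mean on $[0,2t]$ is at least $1/10$. Given $\varepsilon>0$, we can therefore choose $\tau_i\in[0,2t]$ with $D_b(\tau_i)=3i\varepsilon$, for $0\le i\le1/(30\varepsilon)$. The translates by the $\tau_i$ of the set $\{\tau\in[0,t]:D_b(\tau)\le\varepsilon\}$ are disjoint and lie in $[0,3t]$. Hence this set has measure at most $90\varepsilon t$.

Put $\sigma:=\kappa/10^7$ and $t_0:=t/\kappa$. For $t_0<\log p\le t$, convexity gives $\phi(p)(e\kappa)^{(\log p)/t}\ll\kappa^2(\log p)/(pt)$. The Brun–Titchmarsh theorem, on intervals of logarithmic length $1/\sigma$, now yields
$$\sum_{t_0<\log p\le t}\frac{\phi(p)(e\kappa)^{(\log p)/t}}{(1+D_b(\log p))^\sigma}\ll\frac{\kappa^2}t\int_0^t\frac{\mathrm d\tau}{(1+D_b(\tau))^\sigma}\ll\kappa.\tag{4.7}$$

Write $a=b_1b_5p_1\cdots p_h$. Here $b_i$ is the product of the prime factors $p\le e^{t_0}$ with $p\equiv i\pmod8$. The remaining primes $p_j$ are taken in all $h!$ orders, with weight $1/h!$.

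Start from the pair $(b_1,b_5)$, and adjoin each $p_j$ in turn to the first member of the pair that is not dense. Such a member always exists, by our hypothesis on $a$. Adjoining $p$ to $b$ multiplies $|A(b)|$ by $1+D_b(\log p)$. At the end, both measures are at most $\log X$. Hence
$$1\le\Big(\frac{(\log X)^2}{|A(b_1)||A(b_5)|}\Big)^\sigma\prod_{j\le h}\big(1+D_{b(j)}(\log p_j)\big)^{-\sigma},$$
where $b(j)$ is the member to which $p_j$ is adjoined. Insert this inequality, and sum over $p_h,\dots,p_1$ in this order by (4.7). Summing over $h$, we bound the sum of the lemma by
$$C^\kappa\prod_{i=1,5}\sum_{b_i}\phi(b_i)\big(\log X/|A(b_i)|\big)^\sigma.\tag{4.8}$$

For squarefree $b$, Cauchy's inequality and the Fejér kernel give
$$\frac1{|A(b)|}\ll\frac{\#\{d,d'\mid b:|\log(d/d')|\le1\}}{4^{\omega(b)}}\ll\int_0^1\prod_{p\mid b}\cos^2(\tfrac12\vartheta\log p)\,\mathrm d\vartheta.$$
Give $b_i$ the law proportional to $\phi$. By the prime number theorem modulo 8, the mean of the last product is at most $C^\kappa\min(1+\vartheta t_0,t_0/t_*)^{-\kappa/4}$. The same bound holds for the mean of its $\sigma$-th power. Since $(t_0/t_*)^{\kappa/4\sigma}\ge t_0$, Minkowski's inequality shows that $|A(b_i)|^{-\sigma}$ has mean at most $C^\kappa t_0^{-\sigma}$.

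Thus (4.8) is at most $C^\kappa(t_0/t_*)^\kappa\kappa^{22\sigma}$, which is sufficient for large $\kappa$. ∎

### 4.4. Unbalanced integers

**Lemma 4.3.** *The regular unbalanced elements of $\mathcal N$ have measure $\ll2^{-\kappa}e^{O(\kappa/\log\kappa)}M$.*

*Proof.* Put $\theta:=\kappa^{-1/2}$, and let $m_\theta$ be the product of the prime factors of $m^\circ$ not exceeding $X^\theta$. Arrange these primes in increasing order. Let $a$ be the longest initial product that is $\le X^{1/2-2\theta}$, and put $j:=\omega(m^\circ/a)$.

If $a=m_\theta$, then $j\le\sqrt\kappa$, and we set $u:=\sqrt\kappa$ and $w:=X^\theta$. Otherwise $a>X^{1/2-3\theta}>X^{1/3}$, and we set
$$w:=P^+(a),\qquad u:=\lfloor\log X/\log w\rfloor,\qquad t:=(\log X)/u.$$
In both cases $j\le u$, and (4.4) applies to $m^*a$ and $w$. Put $j_0:=\kappa/(\log\kappa)^2$.

*Case 1: $j\le j_0$ and $u\le\kappa^{10}$.* By (4.4), the measure is
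$$\ll\frac{\kappa^{10}x}{\mathcal L}\sum_{j\le j_0}\ \sum_{\substack{n\le x\\\omega(n)=k-j}}\frac{\mathfrak b(n)}n
\ll\frac{\kappa^{10}xG(\kappa)}{\mathcal L\,\Gamma(\kappa+1)}\sum_{j\le j_0}\frac{L^{k-j}}{(k-j)!}\ll\kappa^{10+j_0}2^{-\kappa}M.$$
We used (4.1) for $n>x^{1/L}$ and (4.5) for smaller $n$. This bound is acceptable.

In the other cases $a\ne m_\theta$. Under the law proportional to $\phi$, the variable $\omega(m^*)$ is a sum of independent Bernoulli variables, with variance $\asymp k$. It thus takes each value with probability $\ll1/\sqrt k$. By (4.2), (4.4) and (4.5), the contribution of a given $u$ is
$$\ll Mu\Big(\frac{2\kappa}u\Big)^\kappa\Big(\frac{t_*}t\Big)^\kappa\sum_{(a,j)}\phi(a)\kappa^j,\tag{4.9}$$
where the sum runs over the pairs that occur. We shall also use the bound
$$\sum_{a\in\mathcal D(t)}\phi(a)a^{\tau/t}\le(t/t_*)^\kappa\exp(C\kappa e^\tau)\qquad(\tau\ge0).\tag{4.10}$$

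*Case 2: $u>\kappa^{10}$.* Take $\tau=6\log\kappa$. Since $a>X^{1/3}$, we have $\kappa^j\le\kappa^{-u}a^{\tau/t}$. By (4.10), the sum of (4.9) over these $u$ is $\ll e^{-\kappa}M$.

There remains the range $j_0<j\le u\le\kappa^{10}$. Let $a_1$ be the shortest initial product of $a$ such that $A^+(a_1)$ contains an interval of length $t$. Put $a_1:=a$ if there is none, and write $a=a_1a_2$. We claim that
$$m_\theta/a\le a_1X^{7\theta}.\tag{4.11}$$

This is clear if $a_2<X^\theta$, for then $a_1>X^{1/2-4\theta}$. Otherwise, observe that adjoining a prime $p$ extends an interval of length $\ge\log p$ by $\log p$. Adjoin the primes of $a_2$, and then the other primes of $m_\theta$. We see that $A^+(m_\theta)$ contains $[\log a_1,\log(m_\theta/a_1)]$. Since $m$ is unbalanced, we must have $m_\theta/a_1<\sqrt X$, and (4.11) follows.

From (4.11) we obtain
$$j\le(\log a_1)/t+7\theta u+2\sqrt\kappa.\tag{4.12}$$
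Also, in this range, $(2\kappa/u)^\kappa\le(2\log^2\kappa)^\kappa$.

*Case 3: $\log P^+(a_1)\le\theta t$.* Let $a':=a_{\le\exp(\theta t)}$, a multiple of $a_1$. By (4.12) and the inequality $j>j_0$,
$$a^{1/t}a'^{\,1/(\theta t)}\ge\exp\Big(\frac u3+\frac{\log a_1}{\theta t}\Big)\ge e^{j\sqrt\kappa/22}\ge\kappa^je^{\kappa^{1.4}}.$$
As in (4.10), we have $\sum_a\phi(a)a^{1/t}a'^{\,1/(\theta t)}\le C^\kappa(t/t_*)^\kappa$. This case contributes $\ll e^{-\kappa}M$.

*Case 4: $\log P^+(a_1)>\theta t$.* Since $\kappa^{7\theta u}\le e^{u/3}\le a^{1/t}$, inequality (4.12) gives
$$\kappa^j\le\kappa^{2\sqrt\kappa}(e\kappa)^{(\log a_1)/t}a_2^{1/t}.$$
The prime factors of $a_2$ lie in $]e^{\theta t},e^t]$, so $\sum\phi(a_2)a_2^{1/t}\le C^\kappa\kappa^{\kappa/2}$. Summation over $P^+(a_1)$ gives a factor $\ll\kappa^2$, and Lemma 4.2 applies to $a_1/P^+(a_1)$. This case contributes
$$\ll(C\log^2\kappa)^\kappa\kappa^{-0.45\kappa}M\ll e^{-\kappa}M.\qquad∎$$

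### 4.5. Completion of the argument

Let $m\in\mathcal N$ be regular and balanced. Take the least $j$ in (R2), and put $y:=y_j$ and $z:=y_{j+1}$. Write
$$m=m_0\,p_1\cdots p_r\,q_1q_2q_3\,m_1\,m^\circ.$$
Here the $p_i$ are the prime factors in $I_0$, the integer $m_0$ is $y$-friable, and the prime factors of $m_1$ lie in $]z,y_*]$.

The *class* of $m$ consists of all integers that satisfy (R2) and (R3) and share with $m$ the following data:

- the index $j$ and the numbers $\omega(m_0)$ and $\omega(m_1)$;
- the boxes containing $m_0$, $m_1$, each $p_i$, each $q_i$, and each prime factor of $m^\circ$.

Distinct classes are disjoint. All members of a class have $k$ prime factors, and their ratios are $1+o(1)$. By (R4), we have $r\ge k/500$, and the number of classes with given $r$ is at most
$$\mathcal L^{r/199+2k/10^5+O(1)}\le\mathcal L^{r/60}.$$

Within a class, the displayed factors vary independently. Choose $d$ as in (4.6) for one member, and split the multiset of boxes of $m^\circ$ accordingly. Every member then has the same positive number of decompositions $m^\circ=dd'$ that respect this splitting. All of them satisfy (4.6), with bounds $1.2$ and $1.8$.

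We apply Theorem 1.3 to the sets of primitive Gaussian integers defined by
$$Ns=m_0p_1\cdots p_r,\quad N\varpi=q_2,\quad N\mu=m_1d,\quad Na=q_1,\quad N\varpi'=q_3,\quad N\nu=d'.$$
For $a$ and for the components of $s$, we take one element from each class of associates. We split the resulting set of $a$ into two sets with distinct norms. Condition (i) follows from (R1), (R3) and the prime number theorem modulo 4.

The terms with $(d,d')>1$ contribute $\ll x/\sqrt{y_*}$ to both sides of (1.2), as in the proof of Lemma 4.1. Every other decomposition of an integer $m$ into six norms corresponds to $256\,\mathfrak r(m)$ sextuples. If $m=n^2+1$, exactly 64 of these satisfy $\bar\alpha\beta=n+i$. Thus each class $\mathcal C$ satisfies
$$\mathbf w_1(\mathcal C)=\{1+o(1)\}\mathbf w_2(\mathcal C)+O\big(x\mathcal L^{-r/33}\big).\tag{4.13}$$
The remainders total $o(M)$, because $M\ge x\mathcal L^{-O_R(1)}$ and $r\to\infty$.

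The classes not contained in $\mathcal N$ lie within a factor $1+o(1)$ of $X/4$ or $X$. By (4.1) and (4.13), their union has measure $o(M)$ for both measures. The elements of $\mathcal N$ that lie in no class are irregular or unbalanced. Lemmas 4.1 and 4.3 therefore give
$$\mathbf w_1(\mathcal N)-M\ll\big\{2^{-\kappa}e^{O(\kappa/\log\kappa)}+o(1)\big\}M.$$
Since $\log2>2/3$, this proves (4.3) and Theorem 1.1. ∎

*Proof of Corollary 1.2.* By [20], we have $\sum_{n\le x}(e\varrho)^{\omega(n^2+1)}\ll_\varrho x\mathcal L^{e\varrho-1}$. Hence the $n$ with $\omega(n^2+1)>3\varrho L$ are negligible. Multiply the formula of Theorem 1.1 by $(\pm\varrho)^k$ and sum over $k\le3\varrho L$. The weights $(\varrho L)^{k-1}/(k-1)!$ concentrate on $k\sim\varrho L$. We may thus replace $\kappa$ by $\varrho$, and both estimates follow. ∎

## 5. Limitations

Theorem 1.1 does not prove (1.1) for any fixed $\kappa$. Its implied constant is very large, and it gives nothing new near the normal value $\kappa=1$. We have not made $x_0(R)$ explicit, nor treated other quadratic polynomials.

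The proof allows any constant smaller than $\log2$ in place of $2/3$. This is the limit of the method. For the measure $\mathbf w_2$, the elements of $\mathcal N$ with a prime factor exceeding $2\sqrt m$ have limiting proportion
$$\int_{1/2}^1\kappa(1-t)^{\kappa-1}\frac{\mathrm dt}t\asymp2^{-\kappa},$$
and none of them is balanced. A smaller exponential error term would require an asymptotic count of these values of $n^2+1$, which is a form of Chebyshev's problem on their largest prime factor.
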